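\documentclass[11pt]{article}
\usepackage[top=0.75in,bottom=1in,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
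\newcommand{\NA}{\mathrm{NA}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fut}{Fut}

\begin{document}
\title{\textbf{The Yau--Tian--Donaldson correspondence for the coupled constant scalar curvature K\"ahler equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a tuple of K\"ahler classes on a compact K\"ahler manifold contains coupled cscK metrics, in the sense of Datar--Pingali, if and only if it is equivariantly uniformly K-stable for the coupled Donaldson--Futaki invariant of Futaki--Shi. Both conditions are equivalent to the coercivity of the coupled K-energy modulo automorphisms. The classes need not be rational, and nothing is assumed about the automorphism group. For a single class we obtain the uniform Yau--Tian--Donaldson correspondence for transcendental K\"ahler classes in the presence of automorphisms.
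\end{abstract}

\tableofcontents

\section{Introduction}

The Yau--Tian--Donaldson problem asks for a stability condition equivalent to the existence of a constant scalar curvature K\"ahler (cscK) metric in a given class. Chen--Cheng \cite{CC} reduced it to the coercivity of the K-energy. For polarized manifolds, following work of Li \cite{Li22,Li23}, it was solved by Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang \cite{DZ} with modified stability notions, and by Trusiani \cite{Tr1} with uniform K-stability itself. For a transcendental class, Trusiani \cite{Tr2}, building on \cite{MP,MW}, proved the correspondence when the reduced automorphism group is trivial. The case with automorphisms is left open there.

This paper concerns the coupled problem. Let $X$ be a compact connected K\"ahler manifold of dimension $n$, let $\alpha_0,\dots,\alpha_m$ be K\"ahler classes, and put $V_i=\alpha_i^n$. Following Datar--Pingali \cite{DP}, K\"ahler forms $\omega_i\in\alpha_i$ are called \emph{coupled cscK} (ccscK) metrics if
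\begin{equation}\label{ccscK}
\frac{\omega_0^n}{V_0}=\dots=\frac{\omega_m^n}{V_m},\qquad S(\omega_0)-\sum_{i=1}^m\tr_{\omega_0}\omega_i=\hat s,
\end{equation}
where $\hat s=n(c_1(X)-\sum_{i\ge1}\alpha_i)\cdot\alpha_0^{n-1}/V_0$. For $m=0$ this is the cscK equation. For $\sum_i\alpha_i=c_1(X)$ it is the coupled K\"ahler--Einstein equation of Hultgren--Witt Nystr\"om \cite{HWN}, for which Fujita--Hashimoto \cite{FH} gave a criterion in terms of Ding stability.

Futaki--Shi \cite{FS1} studied the coupled K-energy $\cM$, whose critical points solve \eqref{ccscK}. They computed its slopes and showed that the existence of a solution implies coupled K-semistability. In \cite{FS2} they strengthened the conclusion to coercivity of $\cM$ and to uniform stability. These are necessary conditions. The sufficiency of coercivity is announced in \cite{FS2} for a forthcoming paper. We prove that coercivity and uniform stability are both sufficient.

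Let $\Aut_r(X)\subset\Aut_0(X)$ be the reduced automorphism group, generated by the holomorphic vector fields with zeros. Fix a compact connected subgroup $K\subset\Aut_r(X)$ containing a maximal compact torus $T$. The main examples are $T$ itself and a maximal compact subgroup. Let $Z$ be the identity component of the centre of $K$, with Lie algebra $\fz$ and complexification $Z_\C$. We write $\cH_i\subset\cE^1_i$ for the spaces of K\"ahler and finite energy potentials in $\alpha_i$, and $J_i$ for Aubin's functional.

\begin{theorem}\label{thm:coercive}
The following are equivalent.\\
$(\mathrm i)$ The classes $(\alpha_i)$ contain ccscK metrics.\\
$(\mathrm{ii})$ $\cM$ attains its infimum on $\prod_i\cE^1_i$.\\
$(\mathrm{iii})$ For some $\delta,C>0$ we have $\cM(u_0,\dots,u_m)\ge\delta\inf_{\sigma\in\Aut_0(X)}\sum_iJ_i(\sigma\cdot u_i)-C$ on $\prod_i\cH_i$.\\
$(\mathrm{iv})$ For some $\delta,C>0$ we have $\cM(u_0,\dots,u_m)\ge\delta\inf_{\sigma\in Z_\C}\sum_iJ_i(\sigma\cdot u_i)-C$ for all $K$-invariant $u_i\in\cH_i$.
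\end{theorem}

Here (i)$\Rightarrow$(ii) is proved in \cite{FS1} and (i)$\Rightarrow$(iii) is \cite[Theorem 1]{FS2}. For $K$ maximal compact, (i)$\Rightarrow$(iv) is \cite[Theorem 4]{FS2}.

By a \emph{test configuration} we mean a smooth, compactified, relatively K\"ahler cohomological test configuration dominating $X\times\PP^1$ \cite{DeR,SD}. For test configurations $(\cX_i,\cA_i)$ of $(X,\alpha_i)$, the coupled Donaldson--Futaki invariant of \cite{FS1}, multiplied by $n!$, is
\begin{equation}\label{DF}
\DF_c=\frac{K_{\cX_0/\PP^1}\cdot\cA_0^n}{V_0}+\frac{\hat s\,\cA_0^{n+1}}{(n+1)V_0}+\sum_{i=1}^m\left(\frac{\cA_i\cdot\cA_0^n}{V_0}-\frac{\cA_i^{n+1}}{(n+1)V_i}\right).
\end{equation}
A $K$-equivariant test configuration can be twisted by a rational element $\xi\in\fz_{\mathbb Q}$, and we write $J^\NA(\cX_{i,\xi},\cA_{i,\xi})$ for the non-Archimedean $J$-functional of the twist (Section \ref{ss:tc}). Our main result is the following.

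\begin{theorem}\label{thm:YTD}
The following are equivalent.\\
$(\mathrm i)$ The classes $(\alpha_i)$ contain ccscK metrics.\\
$(\mathrm{ii})$ There is $\delta>0$ such that every tuple of $K$-equivariant test configurations satisfies
\[
\DF_c\big((\cX_i,\cA_i)_{i=0}^m\big)\ge\delta\inf_{\xi\in\fz_{\mathbb Q}}\sum_{i=0}^mJ^\NA(\cX_{i,\xi},\cA_{i,\xi}).
\]
$(\mathrm{iii})$ There is $\delta>0$ such that every such tuple satisfies $\DF_c\ge\delta\inf_{\xi\in\fz_{\mathbb Q}}J^\NA(\cX_{0,\xi},\cA_{0,\xi})$.\\
If $\alpha_i=c_1(L_i)$ for ample line bundles $L_i$, it suffices to consider ample algebraic test configurations.
\end{theorem}

For $K$ maximal compact, (i)$\Rightarrow$(ii) is \cite[Theorem 5]{FS2}. The converse does not assume that $\Aut_r(X)$ is reductive. Uniformity cannot be dropped, in view of \cite{Liu} and Remark \ref{rem:sharp}. The case $m=0$ settles the question left open in \cite{Tr2}.

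\begin{corollary}
A K\"ahler class $\alpha$ on a compact K\"ahler manifold contains a cscK metric if and only if there is $\delta>0$ such that $\DF(\cX,\cA)\ge\delta\inf_{\xi\in\fz_{\mathbb Q}}J^\NA(\cX_\xi,\cA_\xi)$ for all $K$-equivariant test configurations of $(X,\alpha)$.
\end{corollary}

The passage from Theorem \ref{thm:coercive} to Theorem \ref{thm:YTD} rests on an approximation theorem for one class. Below, $H$ is the entropy and $H^\NA$ its non-Archimedean version.

\begin{theorem}\label{thm:approx}
Let $\alpha$ be a K\"ahler class and $K\subset\Aut_r(X)$ any compact connected subgroup. Let $(u_t)$ be a $K$-invariant finite energy geodesic ray with $h:=\limsup_{t\to\infty}H(u_t)/t<\infty$. For every $\eps>0$ there is a $K$-equivariant test configuration $(\cX,\cA)$, with compatible ray $(\chi_t)$, such that
\[
\limsup_{t\to\infty}\frac{d_1(u_t,\chi_t)}t\le\eps,\qquad H^\NA(\cX,\cA)\le h+\eps .
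\]
\end{theorem}

For polarized manifolds this is contained in \cite{Li22,Tr1}, and for trivial $K$ it can be obtained from \cite{MP,MW,Tr2}. Our proof takes three ideas from earlier work: Li's comparison of a ray with its multiplier ideal approximants through the entropy \cite{Li22}, the log discrepancy models of Darvas--Zhang \cite{DZ}, and the Jacobian bound for discrepancies of Trusiani and Boucksom \cite{Tr1}. It does not use the non-Archimedean Calabi--Yau theorem or the differentiability of the volume. They are replaced by a comparison of fibrewise and global envelopes (Lemma \ref{lem:env}), and every step is equivariant.

Two further ingredients are specific to the coupled problem. One is a Laplacian estimate (Lemma \ref{lem:lap}), which turns the integral estimates of Chen--Cheng into smooth estimates for all $m+1$ potentials. The other is a formula for the slope of the K-energy after minimizing over $u_1,\dots,u_m$ (Proposition \ref{prop:slope}).

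\paragraph{Organization of the paper} Section \ref{sec:back} collects background on energy functionals and test configurations. Section \ref{sec:exist} contains the a priori estimates and the proof of Theorem \ref{thm:coercive}. Theorem \ref{thm:approx} is proved in Section \ref{sec:approx}, and Theorem \ref{thm:YTD} in Section \ref{sec:YTD}.

\section{Background}\label{sec:back}

We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, $\Ric(\omega)=-dd^c\log\omega^n$ and $\Delta_\omega=\tr_\omega dd^c$. We fix $K$-invariant K\"ahler forms $\theta_i\in\alpha_i$. The index $i$ is omitted when only one class is involved, and a superscript $K$ denotes invariant potentials.

\subsection{Finite energy classes}

On the space $(\cE^1,d_1)$ of finite energy $\theta$-psh functions put $\MA(u)=V^{-1}(\theta+dd^cu)^n$. Let $E$ be the primitive of $\MA$ with $E(0)=0$, and set
\[
J(u)=\int u\MA(0)-E(u),\qquad I(u,v)=\int(u-v)(\MA(v)-\MA(u)).
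\]
Let $H(u)\ge0$ be the entropy of $\MA(u)$ relative to $\MA(0)$. For a closed real $(1,1)$-form $\eta$ put $\bar\eta=n[\eta]\cdot\alpha^{n-1}/V$, and let $\cJ_\eta$ be the functional with $\cJ_\eta(0)=0$ and first variation $(\tr_{\theta+dd^cu}\eta-\bar\eta)\MA(u)$. For $\sigma\in\Aut_0(X)$, let $\sigma\cdot u$ be the potential of $\sigma^*(\theta+dd^cu)$ with $E(\sigma\cdot u)=E(u)$. We use the following standard facts \cite{BBEGZ,BDL,Dar,DR}.

\begin{itemize}
\item $E$ is concave, $1$-Lipschitz, and affine along finite energy geodesics. We have
\begin{equation}\label{conc}
\int(v-u)\MA(v)\le E(v)-E(u)\le\int(v-u)\MA(u),
\end{equation}
and $d_1(u,v)=E(v)-E(u)$ when $u\le v$.
\item $I\le Cd_1$, $I$ satisfies a quasi-triangle inequality, and $I(u,v)=0$ only if $u-v$ is constant. Both $J$ and $\cJ_\theta=I(0,\cdot)-J$ lie between $I(0,\cdot)/(n+1)$ and $I(0,\cdot)$.
\item $|\sup u|\le C(1+d_1(0,u))$. On $\{E=0\}$ we have $C^{-1}J-C\le d_1(0,\cdot)\le CJ+C$.
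\item $H$ is lower semicontinuous, and a set on which $H$ and $d_1(0,\cdot)$ are bounded is relatively compact. Moreover
\begin{equation}\label{ent}
\int w\MA(u)\le H(u)+\log\int e^w\MA(0).
\end{equation}
\item Geodesics depend continuously on their endpoints, and $\Aut_0(X)$ acts by isometries. If $\eta\ge0$, then $\cJ_\eta$ is convex along geodesics.
\end{itemize}

We also need two H\"older estimates (see \cite[Appendix A]{BBJ} and \cite{BJ23}). Let $\gamma=2^{-n}$, and let $R\ge1$ bound the distances from $0$ to $u,u',v,v'\in\cE^1$. Then
\begin{align}
\Big|\int(v-v')(\MA(u)-\MA(u'))\Big|&\le C\,d_1(u,u')^\gamma d_1(v,v')^\gamma R^{1-2\gamma},\label{hol1}\\
|\cJ_\eta(u)-\cJ_\eta(u')|&\le C_\eta\,d_1(u,u')^\gamma R^{1-\gamma}.\label{hol2}
\end{align}
In particular $|\cJ_\eta|\le C_\eta(J+1)$.

\subsection{The coupled K-energy}

Let $\langle u_0,\dots,u_n\rangle$ be the analytic Deligne pairing of \cite{SD}. It is convex along tuples of bounded subgeodesics. For $i\ge1$, $u\in\cE^1_0$ and $v\in\cE^1_i$ put
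\[
C_i(u,v)=\cJ_{\theta_i}(u)+\int v\MA_0(u)-E_i(v),
\]
where $\cJ_{\theta_i}$ is taken in the class $\alpha_0$. For bounded potentials,
\[
C_i(u,v)=V_0^{-1}\langle v,u,\dots,u\rangle_{(\theta_i,\theta_0,\dots,\theta_0)}-\bar\theta_iE_0(u)-E_i(v).
\]
By the Chen--Tian formula of \cite{FS1}, the coupled K-energy, multiplied by $n!$, is
\[
\cM(u_0,\dots,u_m)=\cM_{\rm cscK}(u_0)+\sum_{i=1}^mC_i(u_0,u_i),\qquad \cM_{\rm cscK}=H-\cJ_{\Ric\theta_0}.
\]

\begin{theorem}[{\cite[Theorem 8 and Section 3.3]{FS1}}]\label{thm:FS}
On $\prod_i\cE^1_i$, the functional $\cM$ is the greatest lower semicontinuous extension of its restriction to $\prod_i\cH_i$, and it is convex along tuples of geodesics. Along a tuple of weak geodesics with smooth endpoints, its initial derivative is at least its first variation in the direction of the initial velocity. In particular ccscK metrics minimize $\cM$.
\end{theorem}

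The first variation of $\cM$ is $\Aut_0(X)$-invariant. Hence $\cM(\sigma\cdot u_0,\dots,\sigma\cdot u_m)-\cM(u_0,\dots,u_m)=\Fut(\sigma)$ for a character $\Fut\colon\Aut_0(X)\to\R$. This character vanishes on any subgroup having an orbit on which $\cM$ is bounded below.

\subsection{Test configurations and subgeodesic rays}\label{ss:tc}

A \emph{model} is a compact K\"ahler manifold $\cX$ with a $K\times\C^*$-equivariant modification $\cX\to X\times\PP^1$ which is an isomorphism away from the central fibre $\cX(0)=\sum_Pb_PP$. By equivariant resolution, any two models are dominated by a third whose central fibre has simple normal crossing (snc) support.

A \emph{model function} $f$ is an $\R$-divisor $D$ supported on the central fibre of a model, identified with its pull-backs to higher models. We regard it as the function $f(P)=\ord_P(D)/b_P$ on components $P$ of central fibres. We use two examples.
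\begin{itemize}
\item If $\fa$ is an invariant ideal cosupported on $\cX(0)$, then $\log|\fa|$ is the model function $P\mapsto-\ord_P(\fa)/b_P$.
\item The \emph{log discrepancy} $a_\cX$ is the model function of $K_{\cX/X\times\PP^1}+\cX(0)_\red-\cX(0)$. It is non-negative, because the pair $(X\times\PP^1,X\times0)$ is log canonical.
\end{itemize}
Put $\cA_f=\alpha+[D]$, with pull-backs understood. We call $f$ \emph{K\"ahler} if $\cA_f$ is relatively K\"ahler on some model. The $K$-equivariant test configurations are exactly these pairs $(\cX,\cA_f)$ \cite[Proposition 3.10]{SD}. Every model carries a K\"ahler model function, as one sees by adding to $\alpha$ a small multiple of the vertical part of a K\"ahler class on $\cX$.

Let $\tau$ be the coordinate on the unit disc $\mathbb D$, and put $t=-\log|\tau|^2$. Each model function $f$ has a smooth invariant \emph{compatible ray} $f_t$, for which $f_t+\log|s_D|^2$ extends smoothly across $\cX(0)$. We write $f_\bullet$ for the corresponding function on $X\times\mathbb D^*$. The ray is unique up to $O(1)$, and $f\le f'$ if and only if $f_t\le f'_t+O(1)$. The form $\theta+dd^cf_\bullet$ extends smoothly across $\cX(0)$, and if $f$ is K\"ahler we choose the ray so that this form is K\"ahler. The ray of $\log|\fa|$ is $\log|\fa|^2+O(1)$, where $|\fa|^2$ is the sum of the squared moduli of local generators.

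A \emph{subgeodesic ray} is a $K\times S^1$-invariant $\theta$-psh function $U$ on $X\times\mathbb D^*$ with $\sup_XU_t\le C(t+1)$. We call $f$ \emph{semipositive} if, for large $t$, $f_\bullet$ differs by a bounded function from a $\theta$-psh function $U$. Semipositive model functions form a convex set.

Let $f$ be semipositive. Choosing first $L$ and then $C$ large, $\max(U,C-Lt)$ extends to a $\theta$-psh function on $X\times\C^*$ that equals $U$ for large $t$. This has two consequences. Averaging over $K\times S^1$ gives a subgeodesic ray equal to $f_t+O(1)$, which we also denote by $f_t$. Secondly, $\cA_f+L[\cX(0)]$ contains a positive current with bounded potentials, so it is nef. Hence $(1-\eps)f+\eps g$ is K\"ahler whenever $g$ is K\"ahler on the same model and $0<\eps\le1$. We refer to this as \emph{perturbation}.

For semipositive $\varphi$ on $\cX$ define
\[
E^\NA(\varphi)=\frac{\cA_\varphi^{n+1}}{(n+1)V},\quad \MA^\NA(\varphi)=\sum_P\frac{b_P\,(\cA_\varphi^n\cdot P)}V\,\delta_P,\quad H^\NA(\varphi)=\int a_\cX\MA^\NA(\varphi).
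\]
These are independent of the model, and they vary continuously under perturbation. The slope formulas of \cite{SD} state that the slope of a Deligne pairing along smooth compatible rays is the corresponding intersection number, and that the slope of $\cM_{\rm cscK}$ is the non-Archimedean Mabuchi functional. In particular, for $\varphi$ K\"ahler and any model function $f$,
\begin{equation}\label{slopes}
\frac{E(\varphi_t)}t\to E^\NA(\varphi),\qquad \frac1t\int f_t\MA(\varphi_t)\to\int f\MA^\NA(\varphi),\qquad \frac{H(\varphi_t)}t\to H^\NA(\varphi).
\end{equation}
The first formula extends to semipositive $\varphi$ by perturbation. For a tuple of K\"ahler model functions $\varphi_i$, \cite[Theorem 1]{FS1} reads
\begin{equation}\label{Mna}
M^\NA_c(\varphi_0,\dots,\varphi_m):=\lim_{t\to\infty}\frac{\cM(\varphi_{0,t},\dots,\varphi_{m,t})}t=\DF_c-\frac{(\cX_0(0)-\cX_0(0)_\red)\cdot\cA_0^n}{V_0}\le\DF_c .
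\end{equation}

Write $Z_\C=Z\times\{\sigma_\xi:\xi\in\fz\}$, normalized so that $\sigma_{t\xi}=\xi(e^{-t/2})$ when $\xi$ is a cocharacter. The twist by a cocharacter $\xi$ changes the identification of the fibre over $\tau$ with $X$ by $\xi(\tau)$. Rational twists are defined through base change; see \cite{His} and \cite[Section 4.1]{FS2}. Thus $\sigma_{t\xi}\cdot\varphi_t$ is, up to a function of $t$, compatible with the twist, and the slope formula gives
\begin{equation}\label{twist}
J^\NA(\cX_\xi,\cA_{\varphi,\xi})=\lim_{t\to\infty}t^{-1}J(\sigma_{t\xi}\cdot\varphi_t).
\end{equation}
This is the only property of twists that we use.

\section{Existence of coupled cscK metrics}\label{sec:exist}

\subsection{The reduced K-energy}

As in \cite[Section 3.5]{FS2}, we minimize over the auxiliary potentials. For $u\in\cE^1_0$ put
\[
\cC_i(u)=\inf_{v\in\cE^1_i}C_i(u,v),\qquad \cM_\red=\cM_{\rm cscK}+\sum_{i=1}^m\cC_i,\qquad \cR=\cM_\red-H .
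\]
For $u\in\cH_0$, Yau's theorem gives $v\in\cH_i$ with $\MA_i(v)=\MA_0(u)$. By \eqref{conc}, this $v$ realizes $\cC_i(u)$. By Theorem \ref{thm:FS}, $\cM_\red$ is convex along geodesics, being a partial infimum of a jointly convex functional.

\begin{lemma}\label{lem:red}
$(\mathrm i)$ If $u\in\cE^1_0$, $v\in\cE^1_i$ and $\sup v=0$, then $-\int v\MA_0(u)\le\frac12|E_i(v)|+C(J_0(u)+1)$.\\
$(\mathrm{ii})$ $\cM(u_0,\dots,u_m)\ge H(u_0)+\frac12\sum_{i\ge1}J_i(u_i)-C(J_0(u_0)+1)$.\\
$(\mathrm{iii})$ $\cR$ satisfies the estimate \eqref{hol2}. In particular $|\cR|\le C(J_0+1)$, and $\cM_\red$ is lower semicontinuous.
\end{lemma}

\begin{proof}
By approximation we may take $v$ smooth. Put $\omega_v=\theta_i+dd^cv$. For small $\eps>0$ we have $0\le\theta_0+\eps dd^cv\le\theta_0+\eps\omega_v$, so
\[
(\theta_0+\eps dd^cv)^n\le\theta_0^n+C\eps\sum_{j=1}^n\omega_v^j\wedge\theta_i^{n-j}.
\]
Integrating $-\eps v$ against this and using \eqref{conc} gives
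\begin{equation}\label{epsv}
-E_0(\eps v)\le C\eps\,(1+\eps|E_i(v)|).
\end{equation}
By \eqref{conc} again, $-\eps\int v\MA_0(u)\le-E_0(\eps v)+\cJ_{\theta_0}(u)$. Fixing $\eps$ small proves (i). Since $J_i(v)\le|E_i(v)|$, (ii) follows.

By (i), the infimum defining $\cC_i(u)$ can be restricted to those $v$ with $\sup v=0$ and $|E_i(v)|\le CR$. For such $v$, \eqref{epsv} gives $d_1(0,\eps v)\le CR$ in $\cE^1_0$. Now apply \eqref{hol1} to the pair $(\eps v,0)$ and \eqref{hol2} to the remaining terms.
\end{proof}

\subsection{A priori estimates}

The next lemma combines the integral method of Chen--He \cite{CH} with P\u aun's treatment of quasi-psh terms \cite{Pau}. Its feature is that no upper bound for $dd^cf$, and no bound for $df$, is required.

\begin{lemma}\label{lem:lap}
Let $\omega=\theta+dd^c\varphi$ be K\"ahler with $\omega^n=e^{G-f}\theta^n$, where $G$ and $f$ are smooth. Suppose that $|\varphi|$, $|f|$ and $\|G\|_{W^{1,2n+2}}$ are at most $A$, and that $dd^cf\ge-A\theta$. Then $\tr_\theta\omega\le C(A,\theta)$.
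\end{lemma}

\begin{proof}
The function $G$ is bounded by Sobolev embedding, so we may assume $n\ge2$. Put $w=\tr_\theta\omega$. The Aubin--Yau inequality and $1/w\le\tr_\omega\theta$ give
\[
\Delta_\omega\log w\ge w^{-1}\Delta_\theta(G-f)-C\tr_\omega\theta .
\]
Since $dd^cf+A\theta\ge0$, we have $w^{-1}\Delta_\theta f\le\Delta_\omega f+A\tr_\omega\theta$. Let $\beta(x)=x^2/2-Bx$ and $y=\log w+f+\beta(\varphi)$. For $B$ large,
\begin{equation}\label{lapy}
\Delta_\omega y\ge w^{-1}\Delta_\theta G+\tr_\omega\theta+|\partial\varphi|^2_\omega-C .
\end{equation}
We multiply by $e^{qy}\omega^n$, $q\ge1$, and integrate. In the term containing $G$ the function $f$ cancels, because $e^{qy}w^{-1}\omega^n=e^{(q-1)y+\beta(\varphi)+G}\theta^n$. Therefore
\[
-\int e^{qy}w^{-1}\Delta_\theta G\,\omega^n=\int e^{qy}w^{-1}\big\langle\partial G,(q-1)\partial y+\beta'(\varphi)\partial\varphi+\partial G\big\rangle_\theta\,\omega^n .
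\]
As $|\cdot|^2_\theta\le w|\cdot|^2_\omega$ on $1$-forms, the right side is at most
\[
\int e^{qy}\Big(\frac q2|\partial y|^2_\omega+|\partial\varphi|^2_\omega+Cq\,w^{-1}|\partial G|^2_\theta\Big)\omega^n .
\]
The first two terms are absorbed in the integrated form of \eqref{lapy}. Now $W=e^y$ is comparable to $w$, $\omega^n$ is comparable to $\theta^n$, and $\tr_\omega\theta\ge C^{-1}w^{1/(n-1)}$. With all integrals and norms taken with respect to $\theta$, we get
\begin{equation}\label{moser}
q\int W^{q-1}|\partial y|^2+\int W^{q+\frac1{n-1}}\le C\int W^q+Cq\int W^{q-1}|\partial G|^2 ,
\end{equation}
with $C$ independent of $q$.

Take $q=n+1$. Young's inequality and the bound on $\partial G$ in $L^{2n+2}$ bound $W$ in $L^{n+1}$. Next, with $r=q-1\ge1$, \eqref{moser} gives $\int|\partial W^{r/2}|^2\le Cr^2\int W^r(W+|\partial G|^2)$, and $W+|\partial G|^2$ is bounded in $L^{n+1}$. The H\"older and Sobolev inequalities yield
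\[
\|W^r\|_{L^{n/(n-1)}}\le Cr^2\|W^r\|_{L^{(n+1)/n}} .
\]
Since $\frac n{n-1}>\frac{n+1}n$, Moser iteration starting from $r=n$ bounds $W$.
\end{proof}

We quote the main estimate of Section 2 of arXiv:1801.05907, which is part of \cite{CC}.

\begin{theorem}[Chen--Cheng]\label{thm:CC}
There is a constant $\kappa_n$ with the following property. Let $\omega=\theta+dd^c\varphi$ be a smooth K\"ahler form with
\[
\omega^n=e^F\theta^n,\qquad \Delta_\omega F=\tr_\omega(\Ric\theta-\beta)-c,\qquad \beta=\beta_0+dd^cf\ge0,\qquad \sup f=0 .
\]
If $p\ge\kappa_n$ and $p'<p$, then $\|F+f\|_{W^{1,2p'}}$ is bounded in terms of $\theta$, $p$, $p'$ and upper bounds for $H(\varphi)$, $\int e^{-pf}\theta^n$, $|c|$ and $|\beta_0|_\theta$.
\end{theorem}

For $u\in\cH_0$ put $\omega_0=\theta_0+dd^cu$, and let $\omega_i\in\alpha_i$ be the K\"ahler form with $\omega_i^n/V_i=\omega_0^n/V_0$. For a closed form $\eta\ge0$ set
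\[
\cS_\eta(u)=S(\omega_0)-\tr_{\omega_0}\Big(\eta+\sum_{i=1}^m\omega_i\Big)-\hat s+\bar\eta .
\]
Then \eqref{ccscK} is the equation $\cS_0(u)=0$, and the first variation of $\cM_\red+\cJ_\eta$ is $-\cS_\eta(u)\MA_0(u)$.

\begin{proposition}\label{prop:est}
Suppose that $\cS_\eta(u)=0$ and $H(u)\le A$, where $\eta\ge0$ varies in a set bounded in $C^\infty$. Then $\omega_0,\dots,\omega_m$ are uniformly equivalent to $\theta_0,\dots,\theta_m$ and are bounded in $C^\infty$.
\end{proposition}

\begin{proof}
Write $\omega_i=\theta_i+dd^c\varphi_i$ with $\sup\varphi_i=0$, and $\omega_0^n=e^F\theta_0^n$. There is $a>0$ such that $\int e^{-a\varphi_i}\MA_0(0)\le C$. By \eqref{conc} and \eqref{ent},
\[
-E_i(\varphi_i)\le\int(-\varphi_i)\MA_i(\varphi_i)=\int(-\varphi_i)\MA_0(u)\le a^{-1}(A+C).
\]
Normalized potentials with bounded energy form an $L^1$-compact set of functions without Lelong numbers. The uniform version of Skoda's theorem therefore bounds $e^{-\varphi_i}$ in $L^p$ for every $p$ (see \cite[Section 1]{BBEGZ}).

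Let $f=\sum_{i\ge1}\varphi_i-\sup\sum_{i\ge1}\varphi_i$, $\beta_0=\eta+\sum_{i\ge1}\theta_i$ and $G=F+f$. Then $\beta_0+dd^cf=\eta+\sum_{i\ge1}\omega_i\ge0$, and the equation becomes
\begin{equation}\label{eqG}
\Delta_{\omega_0}G=\tr_{\omega_0}(\Ric\theta_0-\beta_0)-\hat s+\bar\eta,\qquad \MA_i(\varphi_i)=e^{G-f}\MA_0(0)\quad(0\le i\le m).
\end{equation}
Theorem \ref{thm:CC} bounds $G$ in $W^{1,2n+2}$, and hence in a H\"older space. So $e^{G-f}$ is bounded in $L^2$, and Ko\l odziej's theorem \cite{Kol} bounds every $\varphi_i$. Thus $f$ is bounded, and $dd^cf\ge-\sum_{i\ge1}\theta_i$. Lemma \ref{lem:lap} now applies to each $\varphi_i$, after adding a fixed smooth function to $G$. It shows that $\omega_i$ is uniformly equivalent to $\theta_i$.

In particular the $\varphi_i$ are bounded in $C^1$, so $G-f$ is bounded in a H\"older space. For the complex Monge--Amp\`ere equation with positive H\"older right side, a Laplacian bound implies a $C^{2,a}$ bound for some $a>0$ \cite{Wang}. Schauder estimates, applied alternately to the equations \eqref{eqG}, bound all higher derivatives.
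\end{proof}

\subsection{The continuity method}

\begin{lemma}\label{lem:lin}
Let $\eta\ge0$ and $\cS_\eta(u)=0$. Then $u$ minimizes $\cM_\red+\cJ_\eta$ on $\cE^1_0$. The linearization of $\cS_\eta$ at $u$, from $C^{4,a}/\R$ to the functions of mean zero in $C^a$, is Fredholm of index zero. Its kernel consists of Killing potentials of $\omega_0$, and it is zero if $\eta>0$.
\end{lemma}

\begin{proof}
The first claim follows from Theorem \ref{thm:FS} and the convexity of $\cJ_\eta$.

Vary $u$ along $u+sv_0$. The potential of $\omega_i$ has velocity $v_i$, where $\Delta_{\omega_i}v_i=\Delta_{\omega_0}v_0$. So the linearization is $-\Delta_{\omega_0}^2$ plus a compact operator.

Let $\zeta_i$ be the $(1,0)$-gradient of $v_i$ with respect to $\omega_i$. Integrating by parts and using $\omega_i^n/V_i=\omega_0^n/V_0$, we find the following second derivatives at $s=0$ (compare \cite{Lee} and \cite[Section 3.2]{FS2}):
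\begin{align*}
\cC_i''&=\int\big(|\zeta_0-\zeta_i|^2_{\omega_i}-|\zeta_0|^2_{\omega_0}(\tr_{\omega_0}\omega_i-\bar\theta_i)\big)\MA_0(u),\\
\cJ_\eta''&=\int\big(|\zeta_0|^2_\eta-|\zeta_0|^2_{\omega_0}(\tr_{\omega_0}\eta-\bar\eta)\big)\MA_0(u),\\
\cM_{\rm cscK}''&=\int\big(|\bar\partial\zeta_0|^2+|\zeta_0|^2_{\omega_0}(S(\omega_0)-\bar S)\big)\MA_0(u).
\end{align*}
Here $\bar S$ is the mean scalar curvature, and the norms are normalized to match $dd^c$. The last terms add up to $\int|\zeta_0|^2\cS_\eta(u)\MA_0(u)=0$. If $v_0$ is in the kernel, the total second derivative vanishes. Hence $\bar\partial\zeta_0=0$ and $|\zeta_0|_\eta=0$.
\end{proof}

The next two propositions follow the scheme of Chen--Cheng \cite{CC}.

\begin{proposition}\label{prop:exist}
Let $K'$ be $K$ or the trivial group. Suppose that $v\in\cE^1_0$ satisfies $\cM_\red(v)\le\inf_{\cH_0^{K'}}\cM_\red$. Then for every $b\in\cH_0^{K'}$ there is $w\in\cH_0^{K'}$ with $\cS_0(w)=0$ and $I(b,w)\le(n+1)I(b,v)$.
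\end{proposition}

\begin{proof}
Replacing $\theta_0$ by $\theta_0+dd^cb$ changes $\cM_\red$ by a constant, so we may take $b=0$. Let $\eta'=\Ric\theta_0-\sum_{i\ge1}\omega_i$, with $\omega_i$ determined by $u=0$, and let $\Lambda$ be large. We solve $\cS_\eta(u)=0$ in $\cH_0^{K'}$ along the path
\[
\eta=\Lambda\theta_0+(1-r)\eta'\quad(0\le r\le1),\qquad\text{followed by}\qquad\eta=\lambda\theta_0\quad(\Lambda\ge\lambda>0).
\]
At $r=0$ the function $u=0$ is a solution. All forms on the path are positive, so Lemma \ref{lem:lin} gives openness. By Proposition \ref{prop:est}, it remains to bound the entropy of a solution $w$. Note that $\cM_\red(w)+\cJ_\eta(w)\le\cM_\red(0)$ by Lemma \ref{lem:lin}.

On the first segment, Lemma \ref{lem:red} gives $\cM_\red+\cJ_\eta\ge H+\Lambda\cJ_{\theta_0}-C(J_0+1)\ge H-C$ for $\Lambda$ large. So $H(w)$ is bounded. On the second segment,
\[
\cM_\red(w)+\lambda\cJ_{\theta_0}(w)\le\cM_\red(v)+\lambda\cJ_{\theta_0}(v)\le\cM_\red(w)+\lambda\cJ_{\theta_0}(v).
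\]
Thus $\cJ_{\theta_0}(w)\le\cJ_{\theta_0}(v)$, and so $I(0,w)\le(n+1)I(0,v)$. Therefore $H(w)\le\cM_\red(0)-\cR(w)$ is bounded independently of $\lambda$. Let $\lambda\to0$.
\end{proof}

The following is an equivariant form of \cite[Theorem 2]{FS2}. With the estimates above it has a short proof.

\begin{proposition}\label{prop:unique}
Suppose that ccscK metrics exist. Let $\Sigma$ be the set of $K$-invariant minimizers of $\cM_\red$ on $\cE^1_0$ with $E_0=0$. Then $\Sigma$ is a single $Z_\C$-orbit of smooth solutions of $\cS_0=0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:exist} with $v$ a given solution and $K'=K$. This shows $\Sigma\ne\emptyset$.

Let $v\in\Sigma$, and choose $b_j\in\cH_0^K$ converging to $v$. Proposition \ref{prop:exist} gives solutions $w_j$ with $I(b_j,w_j)\to0$, and hence $I(w_j,v)\to0$. They are minimizers with bounded $J_0$, so their entropies are bounded. By Proposition \ref{prop:est}, $v$ is a smooth solution. For the same reason, the $d_1$ and $C^\infty$ topologies agree on $\Sigma$.

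The set $\Sigma$ is $Z_\C$-invariant, and it is connected by convexity. So it suffices to show that each orbit is open in $\Sigma$. Fix $w\in\Sigma$ and work modulo constants. Let $N$ be the $K$-invariant part of the kernel of the linearization at $w$, and $\Pi$ the $L^2$-projection onto $N$. An element of $N$ defines a Killing field with zeros that commutes with $K$. This field lies in the Lie algebra of $T$ by maximality, and hence in $\fz$. So $N$ is tangent to $Z_\C\cdot w$.

By the implicit function theorem, any $w'\in\Sigma$ near $w$ can be moved by $Z_\C$ to some $w''$ near $w$ with $\Pi(w''-w)=0$. The linearization is bounded below on $\ker\Pi$, and $\cS_0(w'')=\cS_0(w)=0$. Hence $\|w''-w\|_{C^{4,a}}\le C\|w''-w\|^2_{C^{4,a}}$, which forces $w''=w$.
\end{proof}

\subsection{Coercivity}

Call $\cM_\red$ \emph{coercive} if $\cM_\red(u)\ge\delta\inf_{\sigma\in Z_\C}J_0(\sigma\cdot u)-C$ on $\cH_0^K$ for some $\delta,C>0$. The next argument is standard \cite{BBJ,DR}.

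\begin{lemma}\label{lem:ray}
Suppose that $\Fut=0$ on $Z_\C$ and that $\cM_\red$ is not coercive. Let $w\in\cH_0^K$ with $E_0(w)=0$. Then there is a $K$-invariant finite energy geodesic ray $(u_t)$ starting at $w$ with
\[
E_0(u_t)=0,\qquad \cM_\red(u_t)\le\cM_\red(w),\qquad \inf_{\sigma\in Z_\C}d_1(\sigma\cdot w,u_t)=t .
\]
\end{lemma}

\begin{proof}
Using $Z_\C$-invariance, choose $u^j\in\cH_0^K$ with $E_0(u^j)=0$ such that $s_j=d_1(w,u^j)$ satisfies
\[
\cM_\red(u^j)\le s_j/j-j,\qquad s_j\le\inf_\sigma d_1(\sigma\cdot w,u^j)+1/j .
\]
By Lemma \ref{lem:red}(iii), $s_j\to\infty$. Let $u^j_t$ be the unit speed geodesic from $w$ to $u^j$. The triangle inequality gives $d_1(\sigma\cdot w,u^j_t)\ge t-1/j$. Convexity gives $\limsup_j\cM_\red(u^j_t)\le\cM_\red(w)$, so $H(u^j_t)$ is bounded for bounded $t$. A subsequence therefore converges to a geodesic ray, which has the required properties by lower semicontinuity.
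\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coercive}]
The implication (i)$\Rightarrow$(ii) is in Theorem \ref{thm:FS}, and (i)$\Rightarrow$(iii) is \cite[Theorem 1]{FS2}. If (ii) holds, the first component of a minimizer minimizes $\cM_\red$, and Proposition \ref{prop:exist} gives (i).

Assume (iv). Then $\cM_\red$ is coercive. We show that coercivity of $\cM_\red$ implies (i). It forces $\Fut=0$ on $Z_\C$, so a minimizing sequence in $\cH_0^K$ can be translated to have $J_0$ bounded. Its entropy is then bounded. After normalization a subsequence converges to some $v$ with $\cM_\red(v)\le\inf_{\cH_0^K}\cM_\red$, and Proposition \ref{prop:exist} applies. The same argument with $K'$ trivial and $\Aut_0(X)$ in place of $Z_\C$ proves (iii)$\Rightarrow$(i).

Finally assume (i). Then $\cM$ is bounded below, so $\Fut=0$. If $\cM_\red$ were not coercive, Lemma \ref{lem:ray} with $w\in\Sigma$ would give a ray in $\Sigma$ leaving the orbit of $w$. This contradicts Proposition \ref{prop:unique}. Given an invariant tuple, translate it so that $J_0(u_0)$ is within $1$ of its infimum on the $Z_\C$-orbit. Then $\cM\ge\delta J_0(u_0)-C$. Averaging this with Lemma \ref{lem:red}(ii), with a small weight on the latter, gives (iv).
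\end{proof}

\section{Approximation of geodesic rays by test configurations}\label{sec:approx}

In this section we work with one class $\alpha=[\theta]$, and $K\subset\Aut_r(X)$ is any compact connected subgroup. For a quasi-psh function $\psi$, the multiplier ideal $\cI(\psi)$ consists of the germs $h$ with $|h|^2e^{-\psi}$ integrable. The Ohsawa--Takegoshi theorem gives
\begin{equation}\label{OT}
\psi\le\log|\cI(\psi)|^2+O(1)\quad\text{locally}.
\end{equation}

\subsection{Regularization by multiplier ideals}

We need Demailly's regularization \cite{Dem} with a loss of positivity of order $1/k$ (compare \cite{Pop}).

\begin{lemma}\label{lem:dem}
Let $g$ be a K\"ahler model function on $\cX$. There is $c>0$ with the following property. Let $f$ be a model function on $\cX$, and let $U\le f_\bullet+O(1)$ be a subgeodesic ray with $U_t\in\cE^1$ for some $t>0$. Extend $\psi=U-f_\bullet$ across $\cX(0)$ as a quasi-psh function. Then for every $k\ge1$ the ideal $\fa_k=\cI(k\psi)$ is invariant and cosupported on $\cX(0)$, the model function
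\[
\chi_k=\frac{kf+cg+\log|\fa_k|}{k+c}
\]
is semipositive, and $(k+c)\chi_{k,t}\ge kU_t+cg_t-O(1)$.
\end{lemma}

\begin{proof}
The ideal is $K\times S^1$-invariant, so away from $\cX(0)$ its zero set has the form $Y\times\mathbb D^*$. A slice of finite energy has no Lelong numbers. Hence $U$ has none along that slice, and $Y=\emptyset$ by Skoda's theorem. The ideal thus defines a compact subspace, which is then also $\C^*$-invariant. The last inequality is \eqref{OT}.

It remains to prove semipositivity. Put $\Theta=\theta+dd^cf_\bullet$ and $\kappa=\theta+dd^cg_\bullet$. Fix finitely many concentric coordinate balls $B_j\Subset B_j'\Subset B_j''$ such that the $B_j$ cover a neighbourhood of $\cX(0)$. Write $\Theta=dd^c\rho_j$ on $B_j''$. Let $\mathcal B_j$ be the Bergman kernel function of $B''_j$ for the psh weight $k(\psi+\rho_j)$, and put $w_j=\log\mathcal B_j-k\rho_j$. Then $k\Theta+dd^cw_j\ge0$, and $w_j=\log|\fa_k|^2+O(1)$ on $B'_j$ \cite{Dem}.

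We claim that $|w_j-w_l|\le C_0$ on $B_j'\cap B_l'$, with $C_0$ depending only on the balls. Let $x\in B_j'\cap B_l'$. On a ball of fixed radius around $x$ we have $\rho_j-\rho_l=2\operatorname{Re}h$ with $h$ holomorphic. Multiplication by $e^{-kh}$ identifies the two weighted norms there. Take an extremal function for $\mathcal B_j(x)$, multiply it by $e^{-kh}$ and by a cut-off function, and solve $\bar\partial$ on $B_l''$ with the additional weight $2(n+1)\log|z-x|+|z|^2$. H\"ormander's estimate gives $w_l(x)\ge w_j(x)-C_0$, and the claim follows by symmetry.

Choose smooth functions $\nu_j$ with values in $[-C_0-1,0]$, equal to $0$ on $B_j$ and to $-C_0-1$ near $\partial B_j'$. Let $W(x)=\max\{w_j(x)+\nu_j(x):x\in B_j'\}$. Then $k\Theta+c\kappa+dd^cW\ge0$ near $\cX(0)$, where $c$ depends only on $\kappa$ and the $\nu_j$. So $(kf_\bullet+cg_\bullet+W)/(k+c)$ is $\theta$-psh, and it differs from the ray of $\chi_k$ by a bounded function.
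\end{proof}

The following consequence is essentially Li's argument from \cite{Li22}. We state it for measures coming from $\alpha_0$, which may or may not equal $\alpha$.

\begin{corollary}\label{cor:li}
There is $c>0$ with the following property. Let $U\le0$ be a subgeodesic ray for $\theta$ with $U_t\in\cE^1$ for almost every $t$. For each $k\ge1$ there is a semipositive $\varphi$ with $\varphi_t\ge U_t-O(1)$ such that, for all $t$ outside a set of finite Lebesgue measure and all $w\in\cE^1_0$,
\[
(k+c)\int(\varphi_t-U_t)\MA_0(w)\le H(w)+t-c\int U_t\MA_0(w).
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:dem} on $X\times\PP^1$ with $f=g=0$, and put $\varphi=\chi_k$. Since $U\le0$, we get $\varphi_t\ge U_t-O(1)$. By the definition of $\fa_k$,
\[
\int_1^\infty e^{-t}\,dt\int_Xe^{(k+c)\varphi_t-kU_t}\MA_0(0)<\infty .
\]
So the inner integral is at most $e^t$ outside a set of finite measure. Now use \eqref{ent}.
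\end{proof}

\subsection{Fibrewise and global envelopes}

\begin{lemma}\label{lem:limit}
Let $s_j\to\infty$, and let $v_j$ be bounded $K$-invariant $\theta$-psh functions with $\sup v_j\le Ls_j$ and $E(v_j)/s_j\to e\in\R$. Let $(U^j_t)_{0\le t\le s_j}$ be the geodesic from $0$ to $v_j$. Then a subsequence converges in $L^1_{\rm loc}$ to a subgeodesic ray $U\le Lt$. For almost every $t$ we have $U^j_t\to U_t$ in $L^1(X)$ and $E(U_t)\ge\lim_jE(U^j_t)=et$.
\end{lemma}

\begin{proof}
Convexity in $t$ gives $U^j_t\le Lt$, and $\int U^j_t\MA(0)\ge E(U^j_t)=tE(v_j)/s_j$. The lemma follows from the compactness of families of $\theta$-psh functions, Fubini's theorem and the upper semicontinuity of $E$.
\end{proof}

Let $f$ be a model function on $\cX$. Let $p_t$ be the largest $\theta$-psh function on $X$ with $p_t\le f_t$, and put
\[
e(f)=\limsup_{t\to\infty}E(p_t)/t .
\]
The family $(p_t)$ need not be a subgeodesic. We therefore also consider the largest subgeodesic ray $\Psi^f$ with $\Psi^f\le f_\bullet$. It has bounded slices. Every subgeodesic ray $U\le f_\bullet+O(1)$ satisfies $U\le\Psi^f+O(1)$.

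\begin{lemma}\label{lem:env}
$(\mathrm i)$ $E(\Psi^f_t)\ge e(f)\,t-O(1)$ for almost every $t$.\\
$(\mathrm{ii})$ Given $f$ and $L$, there is $C$ such that every semipositive $\chi$ with $-L\le\chi\le f$ satisfies $E^\NA(\chi)\le e(f)$ and
\[
\int(f-\chi)\MA^\NA(\chi)\le C\big(e(f)-E^\NA(\chi)\big)^\gamma .
\]
\end{lemma}

\begin{proof}
(i) Choose $s_j\to\infty$ with $E(p_{s_j})/s_j\to e(f)$, and apply Lemma \ref{lem:limit} to $v_j=p_{s_j}$. It suffices to show that the limit ray satisfies $U\le f_\bullet+O(1)$.

Near a smooth point of $\cX(0)_\red$ lying on a component $P$, take coordinates $(z,z')$ on a polydisc with $\tau=z^{b_P}$. There $f_\bullet=f(P)t+O(1)$. Let $\rho$ be a bounded local potential of $\theta$. For fixed $z'$, the function $U^j+\rho-f(P)t$ is subharmonic in $z$ on the annulus $t_0<t<s_j$. On the circle $t=t_0$ it is bounded above because $U^j_t\le Lt$. On the circle $t=s_j$ it is bounded above because $p_{s_j}\le f_{s_j}$. Both bounds are independent of $j$ and $z'$. By the maximum principle, $U-f_\bullet$ is bounded above near our point.

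Thus $U-f_\bullet$ extends as a quasi-psh function across the smooth locus of $\cX(0)_\red$. It then extends across the singular locus, which has codimension at least two in $\cX$. In particular it is bounded above.

(ii) By perturbation we may assume that $\chi$ is K\"ahler. Subtracting a constant from its ray, we have $\chi_t\le f_t$, and so $\chi_t\le p_t$. Put $D_t=E(p_t)-E(\chi_t)=d_1(\chi_t,p_t)$. Then $\limsup D_t/t=e(f)-E^\NA(\chi)\ge0$. The measure $\MA(p_t)$ is carried by $\{p_t=f_t\}$ \cite{BB}, so \eqref{conc} gives
\[
\int(f_t-\chi_t)\MA(\chi_t)\le D_t+\int(f_t-\chi_t)(\MA(\chi_t)-\MA(p_t)).
\]
Write $f=B(g-g')$ with $g,g'$ K\"ahler on $\cX$. The potentials $g_t$, $g_t'$, $\chi_t$ and $p_t$ have sup norm at most $Ct+O(1)$, with $C$ depending only on $f$ and $L$. By \eqref{hol1}, the last integral is at most $CD_t^\gamma t^{1-\gamma}+o(t)$. Divide by $t$ and use \eqref{slopes}.
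\end{proof}

\subsection{Control of the discrepancy}

For a prime divisor $P$ over a complex manifold $Y$, let $A_Y(P)$ be its log discrepancy, that is, $1$ plus its coefficient in the relative canonical divisor. A \emph{Rees divisor} of an ideal $\fa$ is a prime divisor $P$ on the normalized blow-up of $\fa$ with $\ord_P\fa>0$. The next lemma is a version of the Jacobian argument of Trusiani and Boucksom \cite{Tr1}, which goes back to \cite{ELSV}.

\begin{lemma}\label{lem:jac}
Let $P$ be a Rees divisor of a nonzero ideal $\fa$ on a complex manifold $Y$ of dimension $N$. There are a point $y$ in the image of $P$, an integer $1\le d\le N$ and a germ $h\in\mathcal O_{Y,y}$ such that $|h|^2|\fa|^{-2\mu}$ is integrable near $y$ for all $\mu<d$, and
\[
\ord_Ph=d\,\ord_P\fa-A_Y(P).
\]
The order of $h$ is taken along a branch of $P$ through a point over $y$.
\end{lemma}

\begin{proof}
Let $z$ be a general point of $P$, with image $y$. Let $g_0,\dots,g_r$ generate $\fa$ near $y$, with $g_0$ generating its pull-back at $z$. Let $y_1,\dots,y_N$ be coordinates at $y$. The normalized blow-up is finite over $Y\times\PP^r$ near $z$, so the functions $g_j/g_0$ and $y_j$ immerse $P$ at $z$. After relabelling, the functions
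\[
g_1/g_0,\dots,g_{d-1}/g_0,\ y_1,\dots,y_{N-d}
\]
are coordinates on $P$ at $z$, for some $1\le d\le N$. Define $h$ by
\[
\Omega:=dg_0\wedge\dots\wedge dg_{d-1}\wedge dy_1\wedge\dots\wedge dy_{N-d}=h\,dy_1\wedge\dots\wedge dy_N .
\]
We have $\Omega=g_0^{d-1}dg_0\wedge\bigwedge_{j=1}^{d-1}d(g_j/g_0)\wedge dy_1\wedge\dots\wedge dy_{N-d}$. So $\Omega$ vanishes to order exactly $d\,\ord_P\fa-1$ along $P$. This gives the formula for $\ord_Ph$.

Now pass to a log resolution of $\fa$ near $y$, and let $P'=\{x=0\}$ be a divisor with $e=\ord_{P'}\fa>0$. Each $dg_j$ is $x^e$ times the sum of a holomorphic form and a holomorphic multiple of $dx/x$. Hence $\Omega$ vanishes to order at least $de-1$ along $P'$. Since $(d-\mu)e>0$, the integrability follows.
\end{proof}

We now construct equivariant special Fujita approximations in the sense of \cite{Li23,Tr1,Tr2}. The proof verifies the sufficient condition of Li \cite{Li23}, that discrepancies are bounded by a multiple of the fixed part.

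\begin{proposition}\label{prop:fujita}
Let $f$ be a model function on $\cX$, and let $\eps>0$. There is a K\"ahler model function $\chi\le f$ with
\[
E^\NA(\chi)\ge e(f)-\eps,\qquad\int(f-\chi)\MA^\NA(\chi)\le\eps,\qquad H^\NA(\chi)\le\int a_\cX\MA^\NA(\chi)+\eps .
\]
\end{proposition}

\begin{proof}
Fix a K\"ahler $g\le f$ on $\cX$, and let $c$ be given by Lemma \ref{lem:dem}. By perturbation it suffices to find a semipositive $\chi$.

\emph{Step 1: a reduction.} Put $\psi=\Psi^f-f_\bullet$. We claim that we may assume the following. There are an invariant ideal $\fb$ cosupported on $\cX(0)$, numbers $q>0$, $\lambda\in(0,1)$, $l\in\mathbb N$, and a semipositive $\chi'$, such that
\begin{equation}\label{regular}
f+q\log|\fb|=(1-\lambda)\chi'+\lambda g,\qquad V(\fb)=V(\cI(l\psi)).
\end{equation}
The functions $f^r=(1-r)f+rg$ satisfy $g\le f^r\le f$ and $0\le e(f)-e(f^r)\le\sup(f-f^r)=O(r)$. So it suffices to obtain \eqref{regular} for $f^r$ with $r>0$ arbitrarily small.

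Choose $0<r_1<r_2<\cdots$ below any prescribed bound. Let $\psi_j$ be the function $\psi$ attached to $f^{r_j}$, and put $\fb_j=\cI(l_j\psi_j)$. Write $f^{r_{j+1}}=(1-\kappa)f^{r_j}+\kappa g$ with $0<\kappa<1$. Lemma \ref{lem:dem} gives a semipositive $\chi'$ with
\[
f^{r_{j+1}}+q\log|\fb_j|=(1-\lambda)\chi'+\lambda g,\qquad q=\frac{1-\kappa}{l_j},\quad\lambda=\kappa-\frac{(1-\kappa)c}{l_j}.
\]
We take $l_j$ so large that $\lambda>0$. The left side is then semipositive and at most $f^{r_{j+1}}$. Hence $\psi_{j+1}\ge q\log|\fb_j|^2-O(1)$, and so $V(\fb_{j+1})\subset V(\fb_j)$. A decreasing sequence of compact analytic sets is stationary. Thus $f^{r_{j+1}}$ satisfies \eqref{regular} for large $j$, with $\fb=\fb_j$ and $l=l_{j+1}$.

\emph{Step 2: energy.} Apply Lemma \ref{lem:dem} to $U=\Psi^f$, obtaining $\fa_k$ and $\chi_k$. Since $\Psi^f\ge g_\bullet-O(1)$, we have $g\le\chi_k\le f$. The concavity of $E$ and Lemma \ref{lem:env}(i) give $(k+c)E^\NA(\chi_k)\ge k\,e(f)+cE^\NA(g)$. By Lemma \ref{lem:env}(ii),
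\begin{equation}\label{orth}
E^\NA(\chi_k)\to e(f),\qquad\int(f-\chi_k)\MA^\NA(\chi_k)\to0 .
\end{equation}

\emph{Step 3: Rees divisors.} Choose $B$ with $B\lambda\ge c$ and $p:=Bq\in\mathbb N$. Then
\[
(k+B)f+\log|\fa_k|+p\log|\fb|=(k+c)\chi_k+B(1-\lambda)\chi'+(B\lambda-c)g .
\]
The right side is $k+B$ times a semipositive function. By the maximality of $\Psi^f$,
\begin{equation}\label{key}
\log|\fa_k|^2+p\log|\fb|^2\le(k+B)\psi+O(1).
\end{equation}
Let $P$ be a Rees divisor of $\fa_k$, and take $y,d,h$ from Lemma \ref{lem:jac}. Put $\mu=dk/(k+B)<d$. For a germ $\beta\in\fb^{dp}$ at $y$, \eqref{key} gives
\[
|h\beta|^2e^{-dk\psi}\le C|h|^2|\fa_k|^{-2\mu}|\fb|^{2p(d-\mu)},
\]
which is integrable. So $h\beta\in\cI(dk\psi)$, and $\cI(dk\psi)\subset\fa_k^d$ by the subadditivity theorem \cite{DEL}. Taking orders along $P$, we obtain
\[
A_\cX(P)\le(n+1)p\,\ord_P\fb .
\]
By \eqref{regular} and the Nullstellensatz, $\ord_P\fb\le\nu\ord_P\cI(l\psi)$ for a fixed $\nu$. The maximality of $\Psi^f$ and \eqref{OT} give $\chi_k-f\le l^{-1}\log|\cI(l\psi)|$. Therefore
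\begin{equation}\label{disc}
A_\cX(P)/b_P\le C\,(f-\chi_k)(P),\qquad C=(n+1)p\nu l,
\end{equation}
and $C$ is independent of $k$ and $P$.

\emph{Step 4: entropy.} Let $\cX'$ be a model dominating the normalized blow-up of $\fa_k$. The class $\cA_{\chi_k}$ is pulled back from this blow-up. So $\MA^\NA(\chi_k)$ is carried by Rees divisors of $\fa_k$ and strict transforms of components of $\cX(0)$. For a component $P$ of $\cX'(0)$,
\[
(a_{\cX'}-a_\cX)(P)=\big(A_\cX(P)-\ord_P\cX(0)_\red\big)/b_P .
\]
This vanishes on strict transforms, and is bounded by \eqref{disc} on Rees divisors. Hence
\[
H^\NA(\chi_k)-\int a_\cX\MA^\NA(\chi_k)\le C\int(f-\chi_k)\MA^\NA(\chi_k).
\]
By \eqref{orth}, we can take $\chi=\chi_k$ with $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
After subtracting an affine function of $t$, we may assume $u_t\le0$. Write $E(u_t)=et+O(1)$. Then $-\int u_t\MA(u_t)\le(n+1)|E(u_t)|=O(t)$. Corollary \ref{cor:li}, with $\alpha_0=\alpha$ and $w=u_t$, gives a semipositive $\varphi$ with $\varphi_t\ge u_t-O(1)$ and
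\begin{equation}\label{first}
\int(\varphi_t-u_t)\MA(u_t)\le C_1t/k
\end{equation}
for $t$ outside a set of finite measure. Here $C_1$ is independent of $k$. Note that $E^\NA(\varphi)\ge e$.

Let $\cX$ be an snc model carrying $\varphi$, and put $a=a_\cX$. Let $s_\red$ be the section defining $\cX(0)_\red$. For $\eta>0$, pulling back to $\cX$ shows that
\[
\int_0^\infty e^{-\eta t}\,dt\int_Xe^{a_t}\MA(0)\le C\int_{\cX|_{\mathbb D}}|\tau|^{2\eta}|s_\red|^{-2}\,dV<\infty .
\]
By \eqref{ent}, for $t$ outside a set of finite measure,
\begin{equation}\label{second}
\int a_t\MA(u_t)\le H(u_t)+\eta t .
\end{equation}

Fix $s>0$, and apply Proposition \ref{prop:fujita} to $f=\varphi+sa$ with error $\eps'$. Let $\chi$ be the result. Since $\chi_t\le\varphi_t+sa_t+O(1)$, \eqref{conc} gives
\[
E(\chi_t)-E(u_t)\le\int(\varphi_t-u_t)\MA(u_t)+s\int a_t\MA(u_t)+O(1).
\]
Insert \eqref{first} and \eqref{second}, divide by $t$, and let $t\to\infty$ and then $\eta\to0$. We obtain
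\begin{equation}\label{third}
E^\NA(\chi)-e\le sh+C_1/k .
\end{equation}
Taking slopes in \eqref{conc} gives $\int(\chi-\varphi)\MA^\NA(\chi)\le E^\NA(\chi)-E^\NA(\varphi)\le E^\NA(\chi)-e$. Since $sa=(f-\chi)+(\chi-\varphi)$, it follows that
\[
H^\NA(\chi)\le\int a\MA^\NA(\chi)+\eps'\le h+\frac{\eps'+C_1/k}s+\eps' .
\]
Finally, since $a\ge0$, both $u_t$ and $\chi_t$ are at most $f_t+O(1)$, and hence at most $p_t+O(1)$. So $d_1(u_t,\chi_t)\le2E(p_t)-E(u_t)-E(\chi_t)+O(1)$. By \eqref{third},
\[
\limsup_{t\to\infty}\frac{d_1(u_t,\chi_t)}t\le2e(f)-e-E^\NA(\chi)\le2\eps'+sh+C_1/k .
\]
Choose $s$ small, then $k$ large, then $\eps'$ small.
\end{proof}

\section{Uniform K-stability}\label{sec:YTD}

\subsection{The slope of the reduced K-energy}

\begin{proposition}\label{prop:slope}
For every K\"ahler model function $\varphi$ for $\alpha_0$,
\[
\lim_{t\to\infty}\frac{\cM_\red(\varphi_t)}t=\inf_{\rho_1,\dots,\rho_m}M^\NA_c(\varphi,\rho_1,\dots,\rho_m),
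\]
where $\rho_i$ runs over the K\"ahler model functions for $\alpha_i$.
\end{proposition}

\begin{proof}
Fix $i\ge1$. Put $C_i^\NA(\varphi,\rho)=\lim C_i(\varphi_t,\rho_t)/t$ and $\ell=\liminf\cC_i(\varphi_t)/t$, which is finite by Lemma \ref{lem:red}. Clearly $\limsup\cC_i(\varphi_t)/t\le C_i^\NA(\varphi,\rho)$ for every $\rho$. It suffices to show that $\inf_\rho C_i^\NA(\varphi,\rho)\le\ell$.

Choose $s_j\to\infty$ realizing $\ell$. Let $v_j\in\cH_i^K$ realize $\cC_i(\varphi_{s_j})$, with $\sup v_j=0$. Lemma \ref{lem:red}(i) gives $|E_i(v_j)|\le Cs_j$. After passing to a subsequence, Lemma \ref{lem:limit} yields geodesics $U^j$ and a limit ray $U\le0$, with $E_i(U_t)\ge-Ct$ for almost every $t$. The function
\[
t\mapsto C_i(\varphi_t,U^j_t)+\bar\theta_iE_0(\varphi_t)=V_0^{-1}\langle U^j_t,\varphi_t,\dots,\varphi_t\rangle-E_i(U^j_t)
\]
is convex on $[0,s_j]$. Bound it by its chord and let $j\to\infty$. The measure $\MA_0(\varphi_t)$ is smooth, and $E_i(U_t)\ge\lim_jE_i(U^j_t)$. So for almost every $t$,
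\[
C_i(\varphi_t,U_t)\le\ell t+o(t).
\]
Apply Corollary \ref{cor:li} to $U$ with $w=\varphi_t$. We have $H(\varphi_t)=O(t)$ by \eqref{slopes}, and $-\int U_t\MA_0(\varphi_t)=O(t)$ by Lemma \ref{lem:red}(i). We obtain a semipositive $\rho$ such that, for $t$ outside a set of finite measure,
\[
E_i(\rho_t)\ge E_i(U_t)-O(1),\qquad\int(\rho_t-U_t)\MA_0(\varphi_t)\le Ct/k .
\]
Here $C$ is independent of $k$. Hence $C_i(\varphi_t,\rho_t)\le(\ell+C/k)t+o(t)$ for these $t$. Since $C_i$ is $2$-Lipschitz in its second variable for the sup norm, perturbation gives a K\"ahler $\rho$ with $C_i^\NA(\varphi,\rho)\le\ell+2C/k$.
\end{proof}

The next lemma is Hisamoto's slope formula \cite{His}; see \cite{FH,FS2} for the coupled case.

\begin{lemma}\label{lem:his}
For K\"ahler model functions $\varphi_i$ defining test configurations $(\cX_i,\cA_i)$,
\[
\lim_{t\to\infty}\frac1t\inf_{\sigma\in Z_\C}\sum_iJ_i(\sigma\cdot\varphi_{i,t})=\inf_{\xi\in\fz_{\mathbb Q}}\sum_iJ^\NA(\cX_{i,\xi},\cA_{i,\xi}).
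\]
\end{lemma}

\begin{proof}
Put $\Lambda(t,\xi)=\sum_i\int(\sigma_\xi\cdot\varphi_{i,t})\MA_i(0)=\sum_i\big(J_i(\sigma_\xi\cdot\varphi_{i,t})+E_i(\varphi_{i,t})\big)$. Each integrand defines a $\theta_i$-psh function on $X\times\mathbb D^*\times Z_\C$ that is invariant under $S^1\times Z$ acting on the last two factors. So $\Lambda$ is convex, and $q_t(\xi)=(\Lambda(t,t\xi)-\Lambda(0,0))/t$ increases with $t$.

The function $q_1$ is proper. Indeed, it differs by a bounded amount from $\sum_iJ_i(\sigma_\xi\cdot0)$, which is convex, non-negative and zero only at $\xi=0$. Thus, for $t\ge1$, the sets where $q_t$ is at most a given constant are compact and decrease with $t$. This gives $\lim_t\inf_\xi q_t=\inf_\xi\lim_tq_t$. The function $\lim_tq_t$ is finite and convex, hence continuous, so the last infimum can be taken over $\fz_{\mathbb Q}$. Conclude by \eqref{twist}.
\end{proof}

\subsection{The correspondence}

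For a K\"ahler model function $\varphi$ for $\alpha_0$, write $\|\varphi\|=\inf_{\xi\in\fz_{\mathbb Q}}\lim_tJ_0(\sigma_{t\xi}\cdot\varphi_t)/t$. By \eqref{twist}, this is the infimum in Theorem \ref{thm:YTD}(iii). It makes sense for semipositive $\varphi$, and it is $2$-Lipschitz for the sup norm.

\begin{proof}[Proof of Theorem \ref{thm:YTD}]
If (i) holds, take slopes in Theorem \ref{thm:coercive}(iv). By \eqref{Mna} and Lemma \ref{lem:his} this gives (ii), which implies (iii). Assume (iii) from now on.

\emph{Step 1: $M^\NA_c(\varphi_0,\dots,\varphi_m)\ge\delta\|\varphi_0\|$ for all K\"ahler tuples.} We use the usual base change argument \cite{BHJ,DeR,FS1}. Let $d$ be a common multiple of the multiplicities of $\cX_0(0)$. Pull back every $\cX_i$ by $\tau\mapsto\tau^d$, normalize, and resolve equivariantly. This gives semipositive model functions with rays $\varphi_{i,dt}$, and it multiplies $M^\NA_c$ and $\|\varphi_0\|$ by $d$. The normalized base change of $\cX_0$ has reduced central fibre, and the exceptional divisors of its resolution carry no Monge--Amp\`ere mass. So $\DF_c=M^\NA_c$ for the new tuple. Now perturb and apply (iii).

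By Proposition \ref{prop:slope}, every K\"ahler model function $\chi$ for $\alpha_0$ therefore satisfies
\begin{equation}\label{stab}
\lim_{t\to\infty}\cM_\red(\chi_t)/t\ge\delta\|\chi\| .
\end{equation}

\emph{Step 2: geodesic rays.} Let $(u_t)$ be a $K$-invariant finite energy geodesic ray in $\cE^1_0$ with $E_0(u_t)=0$ and $\cM_\red(u_t)\le\ell t+O(1)$. Put
\[
r=\liminf_{t\to\infty}\frac1t\inf_{\sigma\in Z_\C}d_1(\sigma\cdot0,u_t)\ge0 .
\]
We claim that $\ell\ge\delta r/C_2$, where $C_2$ depends only on $\theta_0$.

By Lemma \ref{lem:red}(iii), $h=\limsup H(u_t)/t$ is finite. Choose $t_j\to\infty$ realizing $h$, so that $\limsup\cR(u_{t_j})/t_j\le\ell-h$. For $0<\eps<1$ let $\chi$ be given by Theorem \ref{thm:approx}. The H\"older estimate for $\cR$ gives
\[
\lim_{t\to\infty}\frac{\cM_\red(\chi_t)}t\le H^\NA(\chi)+\limsup_j\frac{\cR(u_{t_j})}{t_j}+C\eps^\gamma\le\ell+\eps+C\eps^\gamma,
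\]
with $C$ independent of $\eps$. On the other hand $|E_0(\chi_t)|\le d_1(u_t,\chi_t)$. So for every $\sigma\in Z_\C$,
\[
C_2J_0(\sigma\cdot\chi_t)+C_2\ge d_1\big(\sigma^{-1}\cdot0,\chi_t-E_0(\chi_t)\big)\ge d_1(\sigma^{-1}\cdot0,u_t)-2d_1(u_t,\chi_t).
\]
Thus $\|\chi\|\ge(r-2\eps)/C_2$. Insert both estimates in \eqref{stab} and let $\eps\to0$. This proves the claim.

\emph{Step 3: conclusion.} The claim applies to the geodesic rays $u_t=\sigma_{t\xi}\cdot0$, with $\ell=\Fut(\sigma_\xi)$. It gives $\Fut(\sigma_\xi)\ge0$ for all $\xi\in\fz$, so $\Fut=0$ on $Z_\C$. If $\cM_\red$ were not coercive, Lemma \ref{lem:ray} with $w=0$ would give a ray with $\ell=0$ and $r=1$. This contradicts the claim. So $\cM_\red$ is coercive, and (i) follows as in the proof of Theorem \ref{thm:coercive}.

Finally, let $\alpha_i=c_1(L_i)$. Then every model is projective, being K\"ahler and Moishezon. A K\"ahler model function with rational coefficients defines an ample algebraic test configuration. On fixed models such functions are dense among the K\"ahler ones, and both sides of (ii) and (iii) are continuous in the coefficients. This proves the last assertion.
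\end{proof}

\begin{remark}\label{rem:sharp}
Take $\alpha_0=\dots=\alpha_m=c_1(L)$. By uniqueness in Yau's theorem, \eqref{ccscK} says that all $\omega_i$ equal one cscK metric. With equal reference forms, \eqref{conc} gives
\[
C_i(u,v)=E(u)-E(v)+\int(v-u)\MA(u)\ge0 .
\]
Hence $\DF_c\ge\DF(\cX_0,\cA_0)$. For ample test configurations, equality forces each $\varphi_i-\varphi_0$ to be constant \cite{BJ22}. So if $(X,L)$ is K-polystable, then $\DF_c\ge0$ on ample tuples, with equality only for product configurations induced by a common action. The counterexample to the non-uniform Yau--Tian--Donaldson conjecture announced by Liu \cite{Liu} thus also contradicts the non-uniform coupled statement, for every $m$.
\end{remark}

\end{document}
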